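\documentclass[10pt,fleqn]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\LL}{\mathcal{L}_\lambda}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Asymmetric Burgers Vortices]{Global stability of asymmetric Burgers vortices\\ at large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Navier--Stokes equations, Burgers vortex, uniqueness, global attractor}
\subjclass[2020]{Primary: 35B40, 35B41, 35Q30, 76D17}

\begin{abstract}
We consider a straight viscous vortex in a strain with asymmetry parameter
$\lambda\in[0,1)$. For every such $\lambda$ and all sufficiently largecirculations, we prove that the Burgers vortex is unique and attracts every
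two-dimensional solution with integrable vorticity and the same circulation.
For small $\lambda$ this holds at all circulations. The proof adapts the
non-resonance mechanism that makes flows on a rapidly rotating sphere zonal
[Wirosoetisno, 2015, DCDS-B 20:1251--1259].
\end{abstract}

\maketitle

\section{Introduction}

In a fluid of unit viscosity subject to the strain
$\frac12(-(1+\lambda)x_1,-(1-\lambda)x_2,2x_3)$, the vorticity $\omega(x,t)$ of a
vortex parallel to the $x_3$-axis obeys
\begin{equation}\label{q:om}
 \partial_t\omega+(K*\omega)\cdot\nabla\omega
 =\LL\omega:=\Delta\omega+\tfrac12\dv(x\omega)+\lambda\MM\omega ,
\end{equation}
where $x\in\R^2$, $K(x)=(-x_2,x_1)/(2\pi|x|^2)$, $\MM\omega=\frac12\dv(x^*\omega)$
and $x^*=(x_1,-x_2)$. Here $\lambda\in[0,1)$ measures the asymmetry of the
strain, and the conserved circulation $\alpha=\int\omega$ is the Reynolds
number. Steady solutions are called Burgers vortices.

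For $\lambda=0$ the Burgers vortex is $\alpha G$, with $G=e^{-|x|^2/4}/(4\pi)$, and
Gallay and Wayne \cite{GW05} proved that it attracts all integrable solutions.
For $\lambda>0$, computations \cite{RS,PP} and formal asymptotics \cite{MKO}
indicate a stable vortex that becomes circular as $|\alpha|\to\infty$. It has
been constructed for small $\alpha$ \cite{GW06}, for small $\lambda$
\cite{GW07} and for large $\alpha$ \cite{M09a,M09b}; see the survey \cite{GM}.
Except at small circulation, the uniqueness and stability results in these works
are local. To our knowledge it has remained open whether other steady states, or
persistent unsteady motions, can exist. Our aim is to rule out both for every
$\lambda<1$ when $|\alpha|$ is large, and for every $\alpha$ when $\lambda$ is
small (Theorem~\ref{t:main}). We do not treat intermediate $\alpha$ with
$\lambda$ not small, nor three-dimensional perturbations.

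The strategy comes from Wirosoetisno's work on the rotating sphere \cite{W}.
There the coefficient that transfers energy between waves and the zonal flow is
a multiple of the fast frequency. The transfer can thus be integrated by parts
in time without small divisors, the non-zonal part is small, and the attractor
is a point. In \eqref{q:om} the fast rotation is generated by the vortex
itself, whose shape is unknown at the outset. We therefore need an identity of
this type that holds for arbitrary vorticity, which is
Lemma~\ref{t:nores}(i). We combine it with the sharp $L^p$ bounds of Carlen and
Loss \cite{CL}. For $\lambda=0$, a comparison with the heat kernel was
combined with the exact evolution of the second moment in \cite{GGL}, and the
pairing of energy with Casimirs that underlies \eqref{q:E} was used in \cite{GS}.

By a solution we mean one in
$C([0,\infty),L^1)\cap L^\infty_{\rm loc}((0,\infty),L^\infty)$. The usual
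fixed-point argument gives a solution for any $\omega(0)\in L^1\cap L^\infty$.
Since $\omega\mapsto-\omega(-x_1,x_2)$ is a symmetry, we may take $\alpha\ge0$.
For $\alpha>0$ it is convenient to use $f=\omega/\alpha$, which satisfies
\begin{equation}\label{q:f}
 \partial_tf+\alpha\,(K*f)\cdot\nabla f=\LL f,\qquad \textstyle\int f=1 .
\end{equation}
We call $f$ \emph{entire} if it is a smooth positive solution on
$\R^2\times\R$ and, for each $\beta<(1-\lambda)/4$, it and its derivatives are
$O(e^{-\beta|x|^2})$ uniformly in time. The constants here may depend on
$\alpha$ and $f$. Lemma~\ref{t:limit} below shows that entire solutions describe
all long-time behaviour. Their decay justifies the integrations by parts that
follow, after replacing $\log f$ by $\log(f+\eps)$ where necessary. It also
makes $\int|\nabla f|^2/f$ bounded in time, because $f>0$ implies
$|\nabla f(x)|^2\le cf(x)\sup_{|y-x|\le1}(f+|\nabla^2f|)$.

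We fix $\lambda_1<1$ and assume $0\le\lambda\le\lambda_1$. The notation
$a\lesssim b$ means $a\le Cb$ with $C$ depending only on $\lambda_1$; the
positive constants $c$ and $C$ have the same dependence. We write $\|\cdot\|_p$
for the $L^p$ norm and $\|w\|_{1,n}=\int(1+|x|)^n|w|$.

Since $K$ is odd, the weak form of \eqref{q:f} is
\begin{equation}\label{q:weak}
\begin{aligned}
 &\ddt\int\varphi f=\int f\,\LL^*\varphi+\alpha B_\varphi(f,f),\qquad
 \LL^*=\Delta-\tfrac12(x+\lambda x^*)\cdot\nabla,\\
 &B_\varphi(f,g):=\frac12\iint K(x-y)\cdot\bigl(\nabla\varphi(x)-\nabla\varphi(y)\bigr)f(x)g(y)\dd x\dd y .
\end{aligned}
\end{equation}
The form $B_\varphi$ vanishes for $\varphi=x_1$, $x_2$ and $|x|^2$. For even
$n\ge4$ and $|y|\le|x|$,
\[
 \bigl|K(x-y)\cdot(|x|^{n-2}x-|y|^{n-2}y)\bigr|
 =\bigl|K(x-y)\cdot y\bigr|\,(|x|^{n-2}-|y|^{n-2})\le n|x|^{n-3}|y| .
\]
The moments $M_n=\int|x|^nf$ thus satisfy $\dot M_2\le4-(1-\lambda)M_2$ and, as
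in \cite{Ma},
\[
 \dot M_n\le n^2M_{n-2}-\tfrac n2(1-\lambda)M_n+n^2\alpha M_1M_{n-3}.
\]
For entire solutions the moments are bounded on $\R$ and $M_j\le M_n^{j/n}$ for
$j\le n$, while the first moments solve homogeneous damped equations. Hence
\begin{equation}\label{q:mom}
 \textstyle\int xf=0,\qquad M_2\lesssim1,\qquad M_{40}\lesssim(1+\alpha)^{40/3}.
\end{equation}
In particular, half of the mass of $f$ lies in a fixed disc, so
$\|f\|_p\gtrsim1$ for $1\le p\le2$.

In polar coordinates $(r,\theta)$, we split a function as $w=\bar w+\tilde w$,
where $\bar w$ is its average in $\theta$. Let
$\psi_w=-(2\pi)^{-1}\log|\cdot|*w$, so that $-\Delta\psi_w=w$ and
$x\cdot K*w=\partial_\theta\psi_w$. The fast rotation is described by
\begin{equation}\label{q:Lam}
 \Lambda w:=(K*G)\cdot\nabla w+(K*w)\cdot\nabla G
 =\partial_\theta\bigl(\Omega w-\tfrac12G\psi_w\bigr),
\end{equation}
where $\Omega=(1-e^{-r^2/4})/(2\pi r^2)$. We have $\Lambda\bar w=0$ and
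$x\cdot K*\bar w=0$.

\section{Entropy Estimate for the Non-Gaussian Part}

We begin with the two balance laws that lead to the key Lemma~\ref{t:nores}. For
probability densities $\rho$ and $\rho'$, let
\[
 H(\rho|\rho')=\int\rho\log(\rho/\rho'),\qquad
 I(\rho|\rho')=\int\rho\,|\nabla\log(\rho/\rho')|^2 .
\]
For an entire solution $f$, put $\delta=f-G$, $H=H(f|G)$, $I=I(f|G)$ and
\[
 E(f)=\frac12\int\psi_ff,\qquad P=\int x_1x_2\,\delta,\qquad Q=\int(x_1^2-x_2^2)\,\delta .
\]
Testing \eqref{q:f} with $\log(f/G)$ and with $\psi_f$, and using
$\int f\,x\cdot\nabla\psi_f=-1/(4\pi)$ and $\|G\|_2^2=1/(8\pi)$, we find
\begin{align}
 &\dot H=-I-\tfrac14\lambda Q,\label{q:dH}\\
 &\dot E=d+\lambda\int\psi_f\,\MM f,\qquad d:=\|G\|_2^2-\|f\|_2^2.\label{q:dE}
\end{align}
The terms containing $\lambda$ are not small. However, they can be expressed
through the form $B_\varphi$, which carries the large factor $\alpha$ in
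\eqref{q:weak}.

\begin{lemma}\label{t:nores}
{\rm(i)} For every smooth and rapidly decaying $f$,
\[
 \int\psi_f\,\MM f=\tfrac12B_{x_1x_2}(f,f).
\]
{\rm(ii)} There is a smooth function $h=h_0(r)\sin2\theta$, with
$|\nabla^jh|\le C_j(1+|x|)^{4-j}$, such that for all smooth and rapidly decaying $w$,
\[
 \Lambda(hG)=-4\MM G,\qquad 2B_h(G,w)=\int(x_1^2-x_2^2)\,w .
\]
\end{lemma}

\noindent
The proof is in Appendix~A. Part (i) reflects the Hamiltonian structure of
inviscid flow in a strain. Up to a factor, $hG$ is the first correction to the
Gaussian found in \cite{MKO,GW07}.

Take $\varphi=x_1x_2$ and $\varphi=h$ in \eqref{q:weak}. Since
$\LL^*(x_1x_2)=-x_1x_2$, $B_h(G,G)=0$ and $\int h\,\MM G=0$, the lemma gives
\begin{align}
 &\ddt\Bigl(E-\frac{\lambda}{2\alpha}P\Bigr)=d+\frac{\lambda}{2\alpha}P,\label{q:key1}\\
 &Q=\frac1\alpha\ddt\int h\delta-\frac1\alpha\int\delta\,\LL^*h-B_h(\delta,\delta).\label{q:key2}
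\end{align}
Identity \eqref{q:key2} has a quadratic remainder with no small factor.
Identity \eqref{q:key1} has none, and we shall use it to control that remainder.

We need one external result, the stability of the logarithmic Sobolev
inequality \cite{DEFFL}. Let $G_p=(p/4\pi)e^{-p|x|^2/4}$. After rescaling, the
result states that there is an absolute constant $c_0>0$ such that, for every
$p>0$ and every probability density $\rho$ on $\R^2$ with $I(\rho|G_p)<\infty$,
\begin{equation}\label{q:lsi}
 D_p(\rho):=\frac1pI(\rho|G_p)-H(\rho|G_p)
 \ge c_0\inf_{\kappa\in\R,\,x_0\in\R^2}\bigl\|\sqrt\rho-\kappa\sqrt{G_p(\cdot-x_0)}\bigr\|_2^2 .
\end{equation}
For given $x_0$ the best $\kappa$ lies in $[0,1]$. Taking $p=1$ shows that $H\le I$.

\begin{theorem}\label{t:ent}
There exists $\alpha_1(\lambda_1)$ such that, for $\alpha\ge\alpha_1$, every
entire solution satisfies
\begin{equation}\label{q:ent}
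 \int_t^{t+1}I\dd\tau\lesssim\alpha^{-2}\qquad\text{for all }t\in\R .
\end{equation}
\end{theorem}

\begin{proof}
We first show, by the method of \cite{CL}, that $d$ controls the distance
\[
 \xi(t):=\inf\bigl\{\|f(t)-\kappa G(\cdot-x_0)\|_2:\ 0\le\kappa\le1,\ x_0\in\R^2\bigr\}.
\]
For $q\in(0,1)$, let $p=1/(1-q)$, $\rho=f^p/\|f\|_p^p$, $D(q,t)=D_p(\rho)$ and
$y(q,t)=\log(\|G\|_p/\|f\|_p)$. As $K*f$ and $x^*$ are divergence-free,
\[
 \partial_t\log\|f\|_p=q\Bigl(1-\frac1p\int\frac{|\nabla\rho|^2}{\rho}\Bigr),
 \qquad \partial_q\log\|f\|_p=\int\rho\log\rho .
\]
Expanding the definition of $D$ gives
\[
 D=\frac1p\int\frac{|\nabla\rho|^2}\rho-1-\int\rho\log\rho+\int G_p\log G_p,
\]
so $\partial_ty+q\,\partial_qy=qD$. Since $y\to0$ as $q\to0$, uniformly in $t$,
\begin{equation}\label{q:y}
 y(q,t)=q\int_0^\infty e^{-\tau}D(qe^{-\tau},t-\tau)\dd\tau\ge0 .
\end{equation}
Thus $\|f\|_p\le\|G\|_p$ for all $p$, and in particular $f\le1/(4\pi)$.

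Now let $q\le\frac12$, that is, $p\le2$. We multiply \eqref{q:lsi} by
$\|f\|_p^p\le1$ and use $|s-s'|\le2|s^{p/2}-s'^{\,p/2}|$ on $[0,1]$ to obtain
$\xi^2\lesssim D$. In the other direction,
\[
 D\le\frac1pI(\rho|G_p)=\frac p{\|f\|_p^p}\int f^p\,|\nabla\log(f/G)|^2\lesssim I .
\]
Moreover $y(\frac12,t)\lesssim1$, so
$d=\|G\|_2^2(1-e^{-2y(1/2,t)})\gtrsim y(\frac12,t)$. With the notation
$F^\sharp(t)=\int_0^\infty e^{-\tau}F(t-\tau)\dd\tau$, formula \eqref{q:y} therefore yields
\begin{equation}\label{q:sharp}
 (\xi^2)^\sharp\lesssim d,\qquad y(q,\cdot)\lesssim qI^\sharp\quad(q\le\tfrac12).
\end{equation}

Next we bound $\delta$ in terms of $I$. With $a=\sqrt f-\sqrt G$, we have
$\|a\|_2^2\le H\le I$ and
\[
 I=4\int|\nabla a+\tfrac14xa|^2=4\|\nabla a\|_2^2+\tfrac14\|xa\|_2^2-2\|a\|_2^2 .
\]
Hence $\|a\|_{H^1}^2+\|xa\|_2^2\lesssim I$. Since $\delta=a(\sqrt f+\sqrt G)$,
$M_2\lesssim1$ and $f\le1$,
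\begin{equation}\label{q:del}
 \|\delta\|_{1,2}+\|\delta\|_2+\|\delta\|_4\lesssim I^{1/2},\qquad
 \|K*\delta\|_\infty\lesssim\|\delta\|_1+\|\delta\|_4\lesssim I^{1/2}.
\end{equation}
Everything so far holds for all $\alpha>0$. From now on $\alpha\ge1$. We write
$|\delta|\le2\sqrt G\,|a|+a^2$ and use $a^2\le f+G$ and the bound on $M_{40}$ in
the region $|x|>\alpha^{2/5}$. This gives
\begin{equation}\label{q:del4}
 \|\delta\|_{1,4}\lesssim I^{1/2}+\alpha^{4/5}I+\alpha^{-1}.
\end{equation}

For the $L^1$ norm we claim that there is $R_0(\lambda_1)\ge1$ such that
\begin{equation}\label{q:del1}
 \|\delta\|_1\lesssim R^2\xi+R^{-1}I^{1/2}\qquad\text{for all }R\ge R_0 .
\end{equation}
As $\|\delta\|_1\le2$, we may assume that $\xi$ is below a small fixed constant.
Take $\kappa$ and $x_0$ for which $\xi'=\|f-\kappa G(\cdot-x_0)\|_2$ is also
below that constant. Half of the mass of $f$ lies in a fixed disc, so
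$\kappa\ge\frac14$ and $|x_0|\lesssim1$. Put $b=\kappa G(\cdot-x_0)-G$ and
$m=1-\kappa+|x_0|$. Then $|b|\lesssim m\,e^{-|x|^2/8}$, $\int b=\kappa-1$ and
$\int xb=\kappa x_0$, whereas $\int\delta=0$ and $\int x\delta=0$. Splitting the
integral at $|x|=R$,
\[
 m\lesssim\int(1+|x|)\,|b-\delta|\lesssim R^2\xi'+R^{-1}(m+\|\delta\|_{1,2}).
\]
For $R\ge R_0$ we absorb $R^{-1}m$ on the left. Then
$\|\delta\|_1\lesssim m+\|b-\delta\|_1$ gives \eqref{q:del1} on letting
$\xi'\to\xi$.

Turning to the energy, we show that it differs from $E(G)$ only at second order.
We have $E(f)-E(G)=\int\psi_G\,\delta+E(\delta)$, where
$|E(\delta)|\lesssim\|\delta\|_2^2+\|\delta\|_{1,1}^2\lesssim I$. By
differentiating in $r$ one checks that
\[
 \psi_G=\psi_G(0)+\frac1{4\pi}\int_0^1\frac{(4\pi G)^s-1}{s}\dd s .
\]
For $p=1+s\in(1,2]$, Taylor's formula reads
\[
 p\int G^s\delta=\|f\|_p^p-\|G\|_p^p-ps\int\!\!\int_{G(x)}^{f(x)}(f(x)-v)\,v^{p-2}\dd v\dd x .
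\]
Since $f,G\le1$, the double integral lies between $0$ and $H$. By
\eqref{q:sharp}, $0\le\|G\|_p^p-\|f\|_p^p\le py\lesssim sI^\sharp$. Thus
$|\int G^s\delta|\lesssim s(I+I^\sharp)$, and
\begin{equation}\label{q:E}
 |E(f)-E(G)|\lesssim I+I^\sharp .
\end{equation}

We can now integrate by parts in time. For $t_0\in\R$ and $0<\eta\le\frac12$, let
\[
 \av F=\frac\eta2\int_\R e^{-\eta|t-t_0|}F(t)\dd t,\qquad J=\av I<\infty .
\]
For bounded $F$ we have $|\av{\dot F}|\le\eta\av{|F|}$. If $F\ge0$, then also
$\frac23\av F\le\av{F^\sharp}\le2\av F$. Averaging \eqref{q:key1} and using
\eqref{q:sharp}, \eqref{q:E} and $|P|\lesssim I^{1/2}$, we obtain
\begin{equation}\label{q:xi}
 \av{\xi^2}\lesssim\av d\lesssim\eta J+\alpha^{-1}J^{1/2}.
\end{equation}
The bounds on $h$ give $|h|+|\LL^*h|\lesssim(1+|x|)^4$ and
$|B_h(\delta,\delta)|\lesssim\|\delta\|_1\|\delta\|_{1,2}$. Substituting
\eqref{q:key2} into \eqref{q:dH} and averaging,
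\[
 J\lesssim\eta J+\alpha^{-1}\av{\|\delta\|_{1,4}}+\av{\|\delta\|_1\|\delta\|_{1,2}} .
\]
By \eqref{q:del}--\eqref{q:del1} and \eqref{q:xi}, this implies
\[
 J\lesssim\bigl(\eta+\alpha^{-1/5}+R^{-1}+R^2\eta^{1/2}\bigr)J
 +\alpha^{-1}J^{1/2}+R^2\alpha^{-1/2}J^{3/4}+\alpha^{-2},
\]
with a constant independent of $R$ and $\eta$. We fix $R$ large, then $\eta$
small, then $\alpha_1$ large, so that the first term on the right is absorbed.
Young's inequality gives $J\lesssim\alpha^{-2}$. As $t_0$ is arbitrary,
\eqref{q:ent} follows.
\end{proof}

\section{Weighted $L^2$ Estimates and the Global Attractor}

The operator $\Lambda$ is antisymmetric for the weight $e^{r^2/4}$, but for
$\lambda\ge\frac12$ the strain is too strong for this weight. We therefore tilt
the weight slightly in the core and weaken it outside. Let $\alpha$ be large and
$\ell=4\sqrt{\log\alpha}$. Take $\chi(r)=\chi_0(r/\ell)$, where $\chi_0$ is a
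fixed smooth cut-off with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$
on $[2,\infty)$. Define $\mu=1-\lambda(1-\chi)\in[1-\lambda,1]$ and
\[
 \Theta=\Theta_0+\frac k\alpha,\qquad
 \Theta_0=\frac12\int_0^rs\mu(s)\dd s,\qquad
 k=\frac{\lambda\mu\chi}{4\Omega}\,x_1x_2 .
\]
Then $(1-\lambda)r^2/4\le\Theta_0\le r^2/4$, and $|k|+|\nabla k|\lesssim(1+r)^4$
with support in $r\le2\ell$. In particular $|e^{k/\alpha}-1|\le\alpha^{-1/2}$. We set
\[
 |w|_0^2=\int w^2e^{\Theta_0},\qquad
 |w|_1^2=\int\bigl(|\nabla w|^2+(1+r^2)w^2\bigr)e^{\Theta_0},\qquad
 N(w)=\int w^2e^{\Theta},
\]
so that $N(w)$ is comparable to $|w|_0^2$. Taking the radial or the non-radial
part does not increase $|w|_0$ or $|w|_1$. For every $R>0$,
\begin{equation}\label{q:interp}
 |w|_0^2\le R^{-2}|w|_1^2+e^{R^2/4}\|w\|_2^2,\qquad
 \|K*w\|_4\lesssim|w|_0,\qquad
 \|K*w\|_\infty^2\lesssim|w|_0|w|_1 .
\end{equation}
The last two bounds follow from $\|K*w\|_4\lesssim\|w\|_{4/3}$ and
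$\|K*w\|_\infty^2\lesssim\|w\|_{4/3}\|w\|_4$.

\begin{lemma}\label{t:gard}
Let $\alpha$ be sufficiently large. If $w$ has the spatial decay of an entire
solution and $\int w=0$, then
\[
 \int(\LL w-\alpha\Lambda w)\,w\,e^\Theta\le-c\,|w|_1^2+C\,|\tilde w|_0|w|_0 .
\]
\end{lemma}

\begin{proof}
With $\zeta=we^{\Theta/2}$, integration by parts gives
\begin{equation}\label{q:pot}
\begin{aligned}
 &\int(\LL w-\alpha\Omega\,\partial_\theta w)\,w\,e^\Theta=-\int\bigl(|\nabla\zeta|^2+U\zeta^2\bigr),\\
 &U=\tfrac14(x+\lambda x^*)\cdot\nabla\Theta-\tfrac14|\nabla\Theta|^2
   -\tfrac12\alpha\Omega\,\partial_\theta\Theta-\tfrac12 .
\end{aligned}
\end{equation}
Our choice of $k$ cancels the strain where $\chi=1$:
\[
 U=\frac{\mu r^2}{16}\bigl(2-\mu+2(1-\mu)\cos2\theta\bigr)-\frac12+O(\ell^5/\alpha)
 \ge\frac{\mu^2r^2}{16}-\frac12-\alpha^{-1/2}.
\]
We claim that $\int(|\nabla\zeta|^2+U\zeta^2)\ge\frac14\|\zeta\|_2^2$ for large
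$\alpha$. Otherwise there are $\alpha_n\to\infty$ and counterexamples $\zeta_n$
of unit $L^2$ norm. These are bounded in $H^1\cap L^2(r^2\dd x)$, so a
subsequence converges in $L^2$. Since $\int\zeta_ne^{-\Theta/2}=0$, the limit is
orthogonal to $e^{-r^2/8}$, the ground state of $-\Delta+r^2/16-1/2$. The
quadratic form of this operator at the limit is at most $\frac14$, which is
impossible because its next eigenvalue is $\frac12$. The claim and the lower
bound on $U$ give $\int(|\nabla\zeta|^2+U\zeta^2)\ge c|w|_1^2$.

It remains to treat the non-local part of $\Lambda$. As
$\int(x\cdot K*w)\,w=B_{|x|^2/2}(w,w)=0$, its contribution is
\begin{equation}\label{q:nonloc}
 \frac\alpha2\int(x\cdot K*w)\,w\,Ge^\Theta
 =\frac\alpha2\int(x\cdot K*\tilde w)\,w\Bigl(Ge^\Theta-\frac1{4\pi}\Bigr).
\end{equation}
For $r\le\ell$ we have $\alpha|Ge^\Theta-1/(4\pi)|\lesssim(1+r)^4$. For $r>\ell$
this quantity is $\lesssim\alpha\le e^{\Theta_0/4}$. Hence \eqref{q:nonloc} is
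bounded by
$C\|K*\tilde w\|_4\,|w|_0\,\|re^{-\Theta_0/4}\|_4\lesssim|\tilde w|_0|w|_0$.
\end{proof}

Two more facts are proved in Appendix~B. The first says that fast rotation
suppresses the non-radial part. It is in the spirit of \cite{CKRZ}, and the
spectral properties of $\Lambda$ behind it are known \cite{M11,G18}. Let $Z$ be
the complex Hilbert space with norm
$\|w\|_Z^2=\|\nabla w\|_2^2+\|(1+r)^3w\|_2^2$, and note that
$\|w\|_Z\lesssim|w|_1$.

\begin{lemma}\label{t:avg}
For each $\eps>0$ there is $C_\eps$ such that, for all $\tau\in\R$ and all
$w\in Z$ with $\int xw=0$,
\[
 \|\tilde w\|_2\le\eps\|w\|_Z+C_\eps\|(\Lambda+i\tau)w\|_{H^{-2}} .
\]
\end{lemma}

\begin{lemma}\label{t:limit}
Let $\omega$ be a solution of \eqref{q:om} with circulation $\alpha\ge0$, and
let $t_n\to\infty$. Along a subsequence, $\omega(t_n)$ converges in $L^1$. The
limit is $0$ if $\alpha=0$, and is $\alpha f(0)$ for some entire solution $f$ if
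$\alpha>0$.
\end{lemma}

We can now state the main result.

\begin{theorem}\label{t:main}
There exist $\lambda_0>0$ and, for each $\lambda_1<1$, a number
$\alpha_*(\lambda_1)$ with the following property. Suppose that either
\[
 \text{\rm(a)}\quad0\le\lambda\le\lambda_1\ \text{ and }\ |\alpha|\ge\alpha_*,
 \qquad\text{or}\qquad
 \text{\rm(b)}\quad0\le\lambda\le\lambda_0\ \text{ and }\ \alpha\in\R .
\]
Then \eqref{q:om} has exactly one steady solution $\omega_*\in L^1\cap L^\infty$
with circulation $\alpha$. Every solution with circulation $\alpha$, of any size
and sign, satisfies
\[
 \lim_{t\to\infty}\|\omega(t)-\omega_*\|_1=0 .
\]
In case {\rm(a)}, $\|\omega_*-\alpha G\|_1\le C(\lambda_1)$.
\end{theorem}

\begin{proof}
The case $\alpha=0$ is contained in Lemma~\ref{t:limit}, so let $\alpha>0$. It
suffices to show that any two entire solutions coincide. Indeed, one exists by
Lemma~\ref{t:limit}. It then equals its time translates and so is steady, and by
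the same lemma it attracts every solution. The last assertion follows from
\eqref{q:ent} and \eqref{q:del}.

We start with case (a) and first bound $g=\alpha(f-G)$ for an entire solution
$f$. The equation for $g$ is
\begin{equation}\label{q:g}
 \partial_tg+\alpha\Lambda g+(K*g)\cdot\nabla g=\LL g+\alpha\lambda\MM G .
\end{equation}
By Lemma~\ref{t:nores}(ii), the large forcing is removed by subtracting
$\gamma=-\lambda hG/4$. The function $w=g-\gamma$ has zero integral and satisfies
\[
 \partial_tw=\LL w-\alpha\Lambda w-(K*g)\cdot\nabla w-(K*g)\cdot\nabla\gamma+\LL\gamma .
\]
Here $|\gamma|_1+|\LL\gamma|_0\lesssim1$, and \eqref{q:del} gives
$\|K*g\|_\infty^2+\|w\|_2^2\lesssim A:=1+\alpha^2I$. Testing with $we^\Theta$
and using Lemma~\ref{t:gard},
\begin{equation}\label{q:N}
 \dot N+c|w|_1^2\le CA\,(1+N).
\end{equation}
By \eqref{q:interp}, it follows that $\dot N+(cR^2-CA)N\le C_RA$ for every $R$.
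Theorem~\ref{t:ent} gives $\int_t^{t+1}A\lesssim1$. We can thus fix $R$ so that
$cR^2-CA$ has integral at least $1$ over each unit interval. Since $N$ is
bounded on $\R$, Gronwall's inequality from $t=-\infty$ gives $N\lesssim1$.
Returning to \eqref{q:N}, we conclude that
\begin{equation}\label{q:gbd}
 |g(t)|_0^2+\int_t^{t+1}|g|_1^2\dd\tau\lesssim1\qquad\text{for all }t .
\end{equation}

Now let $g_1$ and $g_2$ come from two entire solutions, and put $w=g_2-g_1$.
This function has zero integral and zero first moments, and
\begin{equation}\label{q:w}
 \partial_tw+\alpha\Lambda w=F:=\LL w-(K*g_2)\cdot\nabla w-(K*w)\cdot\nabla g_1 .
\end{equation}
Define
\[
 S=\sup_t|w|_0,\qquad \nu=|\tilde w|_0+\alpha^{-1/2}|w|_0\le2S,\qquad
 \nu_*^2=\sup_t\int_t^{t+1}\nu^2\dd\tau .
\]
When we test \eqref{q:w} with $we^{\Theta_0}$, the last two terms of $F$
contribute nothing if $w$ is radial. More precisely, $K*g_2$ has zero flux
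through circles and $K*\bar w$ is azimuthal, so
\begin{align*}
 \int(K*g_2)\cdot\nabla w\;we^{\Theta_0}
 &=-\frac12\int(K*g_2)\cdot\nabla\Theta_0\,(w^2-\bar w^2)\,e^{\Theta_0},\\
 \int(K*w)\cdot\nabla g_1\;we^{\Theta_0}
 &=\int\bigl[(K*\tilde w)\,w+(K*\bar w)\,\tilde w\bigr]\cdot\nabla g_1\,e^{\Theta_0}.
\end{align*}
We estimate these by \eqref{q:interp} and \eqref{q:gbd}. The error made in
replacing $e^{\Theta_0}$ by $e^\Theta$ carries a factor $\alpha^{-1/2}$, which is
included in $\nu$. With Lemma~\ref{t:gard}, we obtain
\[
 \tfrac12\dot N+c|w|_1^2\lesssim\nu S+|g_2|_1^{1/2}|w|_1\,\nu+|g_1|_1|w|_1^{1/2}\nu^{1/2}S .
\]
Young's inequality and $\nu\le2S$ then give
\[
 \dot N+c|w|_1^2\lesssim(1+|g_1|_1+|g_2|_1)^{4/3}\,\nu^{2/3}S^{4/3}.
\]
By H\"older's inequality and \eqref{q:gbd}, the integral of the right-hand side
over any unit interval is $\lesssim\nu_*^{2/3}S^{4/3}$. Since
$|w|_1^2\gtrsim N$, integration from $t=-\infty$ yields
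\begin{equation}\label{q:S}
 S\lesssim\nu_*,\qquad \sup_t\int_t^{t+1}|w|_1^2\dd\tau\lesssim S^2 .
\end{equation}

It remains to see that $\nu_*$ is small compared with $S$. The nonlinear part of
$F$ is the divergence of $-(K*g_2)w-(K*w)g_1$, whose $L^{4/3}$ norm is
$\lesssim S$. Hence $\|F\|_{H^{-2}}\lesssim S$. Let $\vartheta$ be a smooth
function of time, equal to $1$ on $[t_0,t_0+1]$ and supported in
$[t_0-1,t_0+2]$. Then
$(\partial_t+\alpha\Lambda)(\vartheta w)=\vartheta F+\dot\vartheta w$. We take the
Fourier transform in time and apply Lemma~\ref{t:avg} at each frequency. By
Plancherel's theorem and \eqref{q:S},
\[
 \int_{t_0}^{t_0+1}\|\tilde w\|_2^2\dd t\lesssim(\eps^2+C_\eps^2\alpha^{-2})\,S^2 .
\]
Combining this with \eqref{q:interp} and \eqref{q:S},
\[
 S^2\lesssim\nu_*^2\lesssim\bigl(R^{-2}+e^{R^2/4}(\eps^2+C_\eps^2\alpha^{-2})+\alpha^{-1}\bigr)S^2 .
\]
Choosing $R$ large, then $\eps$ small, then $\alpha_*$ large forces $S=0$. This
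proves case (a).

For case (b), take $\lambda_1=\frac14$. By case (a) we may assume that
$0<\alpha\le\alpha_*(\frac14)$. We now use $\Theta=\Theta_0=r^2/4$, for which
\eqref{q:nonloc} vanishes and $U\ge(1-2\lambda)r^2/16-\frac12$ in \eqref{q:pot}.
For small $\lambda$, the spectral gap used in Lemma~\ref{t:gard} gives that
lemma's inequality without its last term. By \eqref{q:dH} and \eqref{q:del} we
have $\dot H+\frac12I\lesssim\lambda^2$, and $H\le I$ then implies
$\int_t^{t+1}I\lesssim\lambda^2$. Testing \eqref{q:g} with $ge^\Theta$,
\[
 \ddt|g|_0^2+c|g|_1^2\lesssim\alpha^2I\,|g|_0^2+\alpha^2\lambda^2 .
\]
If $\alpha\lambda$ is small, it follows that
$\int_t^{t+1}|g|_1^2\lesssim\alpha^2\lambda^2$ for all $t$. For the difference of
two entire solutions, \eqref{q:w} and \eqref{q:interp} give
\[
 \ddt|w|_0^2+c|w|_1^2\lesssim(|g_1|_1^2+|g_2|_1^2)\,|w|_0^2 .
\]
Integrating from $t=-\infty$, we find $w=0$ provided $\alpha_*(\frac14)\lambda_0$
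is small enough.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{t:nores}}

\begin{proof}
Write $z=x-y$. Integrating by parts and symmetrising in $x$ and $y$,
\[
 \int\psi_f\,\MM f=\frac1{4\pi}\iint\frac{z\cdot x^*}{|z|^2}f(x)f(y)
 =\frac1{8\pi}\iint\frac{z_1^2-z_2^2}{|z|^2}f(x)f(y).
\]
For $\varphi=x_1x_2$ we have
$K(z)\cdot(\nabla\varphi(x)-\nabla\varphi(y))=(z_1^2-z_2^2)/(2\pi|z|^2)$. This
proves (i).

For (ii), let $V=G/(2\Omega)=s/(e^s-1)$ with $s=r^2/4$. Since
$e^s-1\ge s+s^2/2+s^3/6\ge1.3\,s^2$, we have $\sup r^2V<4$. Functions of the form
$\Psi=\Psi_0(r)\sin2\theta$ satisfy $\int|\nabla\Psi|^2\ge4\int\Psi^2/r^2$. The
Lax--Milgram lemma therefore gives such a function $\Psi\in\dot H^1$ with
\[
 -\Delta\Psi-V\Psi=2Vx_1x_2 .
\]
It is bounded, and smooth by elliptic regularity. Put
$h=(x_1x_2+\Psi/2)/\Omega$. Then $-\Delta\Psi=hG$ is a Schwartz function, so
$\Psi=\psi_{hG}$ and $|\nabla^j\Psi|\le C_j(1+|x|)^{-j}$. This gives the bounds
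on $h$. By \eqref{q:Lam},
\[
 \Lambda(hG)=G\,\partial_\theta(\Omega h-\Psi/2)=(x_1^2-x_2^2)\,G=-4\MM G .
\]
Finally, using $\nabla G=-xG/2$ and $B_{|x|^2}(hG,w)=0$,
\[
 \int G\,\nabla h\cdot K*w=\frac12\int hG\,x\cdot K*w
 =-\frac12\int w\,x\cdot K*(hG)=-\frac12\int w\,\partial_\theta\Psi .
\]
Hence
\[
 2B_h(G,w)=\int\nabla h\cdot(w\,K*G+G\,K*w)
 =\int w\,\partial_\theta(\Omega h-\Psi/2)=\int(x_1^2-x_2^2)\,w .\qedhere
\]
\end{proof}

\section{Proofs of Lemmas~\ref{t:avg} and \ref{t:limit}}

\begin{proof}[Proof of Lemma~\ref{t:avg}]
The map $w\mapsto\tilde w$ commutes with $\Lambda$, preserves first moments and
does not increase any of the norms involved. We may thus assume $\bar w=0$. If
the lemma fails, there are $\tau_n$ and $w_n$, bounded in $Z$, with
$\|w_n\|_2=1$ and $(\Lambda+i\tau_n)w_n\to0$ in $H^{-2}$. A subsequence converges
weakly in $Z$ and strongly in $L^2$ to some $w\ne0$. Since $\Lambda w_n$ is
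bounded in $H^{-2}$, the $\tau_n$ are bounded. In the limit,
$(\Lambda+i\tau)w=0$ for some $\tau$, with $\bar w=0$ and $\int xw=0$.

Passing to a Fourier component, we may take $w=w_m(r)e^{im\theta}$ with $m\ne0$.
Write $\psi=\psi_w=\psi_m(r)e^{im\theta}$ and $\sigma=-\tau/m$. By \eqref{q:Lam},
\begin{equation}\label{q:eig}
 (\Omega-\sigma)\,w_m=\tfrac12G\psi_m .
\end{equation}
The profile $w_m$ is continuous for $r>0$, and $\Omega'<0$ there. We distinguish
three cases, each based on $\int|\nabla\psi|^2=\int w\,\overline{\psi}$, where
the long bar denotes complex conjugation.

If $\sigma\ge\Omega(0)$, then $w\,\overline\psi\le0$, so $\psi=0$.

If $\sigma=\Omega(r_0)$ with $r_0>0$, then $\psi_m(r_0)=0$. The same argument on
$r>r_0$ shows that $\psi$ vanishes there. For $r<r_0$, \eqref{q:eig} is a
second-order equation for $\psi_m$ whose zeroth-order coefficient has a simple
pole at $r_0$. Since $\psi_m(r_0)=\psi_m'(r_0)=0$ and
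$|\psi_m(r)|\le(r_0-r)\sup_{[r,r_0]}|\psi_m'|$, Gronwall's inequality gives
$\psi=0$.

If $\sigma\le0$, then $w\,\overline\psi\le V|\psi|^2$, with $V$ as in
Appendix~A. The function $r\Omega\cos\theta=-\partial_1\psi_G$ is annihilated by
$\Delta+V$, and $r\Omega>0$. Hence
\[
 0\ge\int\bigl(|\nabla\psi|^2-V|\psi|^2\bigr)
 =\int\Bigl(r^2\Omega^2\Bigl|\Bigl(\frac{\psi_m}{r\Omega}\Bigr)'\Bigr|^2
 +\frac{m^2-1}{r^2}|\psi_m|^2\Bigr).
\]
There are no boundary terms, as $\psi_m$ vanishes at $0$ and at infinity. Thus
$|m|=1$ and $\psi_m$ is a multiple of $r\Omega$, so $w_m$ is a multiple of $rG$.
The condition $\int xw=0$ then gives $w=0$.

In each case we have a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{t:limit}]
Regard \eqref{q:om} as a linear equation with the given divergence-free drift
$u=K*\omega$, and let $T(t,s)$ be its evolution operator. It is a contraction on
$L^1$, and it maps non-zero non-negative functions to positive ones. By Nash's
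argument (see also \cite{CL}), $T(t+1,t)$ maps $L^1$ to $L^\infty$ with a norm
independent of $u$. Thus $\omega$, $u$ and $T(t,2)|\omega(2)|$ are uniformly
bounded for $t\ge2$.

Fix $0<\beta<(1-\lambda)/4$ and let $\Gamma=e^{-\beta|x|^2}$. Outside a large disc,
\[
 (\LL-u\cdot\nabla)\Gamma
 \le\bigl(\beta(4\beta-1+\lambda)|x|^2+2\beta\|u\|_\infty|x|+1\bigr)\Gamma\le-\Gamma .
\]
Let $\omega^R$ be the restriction of $\omega(2)$ to $|x|<R$. The maximum
principle outside the disc gives
$|T(t,2)\omega^R|\le(C'+C_Re^{-t})\Gamma$, with $C'$ independent of $R$. The
remainder $\omega(t)-T(t,2)\omega^R$ is small in $L^1$ for large $R$, uniformly
in $t$.

By this tightness and interior parabolic regularity, a subsequence of
$\omega(t_n+\cdot)$ converges in $C_{\rm loc}(\R,L^1)$ to a smooth solution
$\omega_\infty$ on $\R^2\times\R$ with $|\omega_\infty|\le C'\Gamma$. Interior
estimates on parabolic cylinders of radius $(1+|x|)^{-1}$ give the same bound
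for its derivatives, for any smaller $\beta$.

Since $\|\omega(t)\|_1$ is non-increasing, $\|\omega_\infty(t)\|_1$ is constant.
If $\omega_\infty$ took both signs at some time, its positive and negative parts
would overlap immediately afterwards and this norm would decrease strictly. So
$\omega_\infty$ has one sign. It vanishes if $\alpha=0$, and
$\omega_\infty/\alpha$ is an entire solution if $\alpha>0$.
\end{proof}

\end{document}
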